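\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wM}{\widetilde{M}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\Per}{Per}
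\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Cohom}{Cohom}

\title[Infinitely Many $G$-Invariant Minimal Hypersurfaces]{Infinitely Many $G$-Invariant Minimal Hypersurfaces in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a compact Lie group $G$ act by isometries on a closed Riemannian manifold $M^{n+1}$ with cohomogeneity at least $3$. We prove that $M$ contains infinitely many closed embedded $G$-invariant minimal hypersurfaces, each smooth outside a set of dimension at most $n-7$. Nothing is assumed about the dimension, the metric or the non-principal orbits, and the bound on the cohomogeneity is sharp. When $G$ is trivial, this extends Song's solution of Yau's conjecture to all dimensions. The main step is to attach cylindrical ends along a stable minimal hypersurface that may be singular.
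\end{abstract}

\maketitle

\section{Introduction}

The min-max theory of Almgren \cite{Alm}, Pitts \cite{Pit} and Schoen--Simon \cite{SS} produces, in every closed Riemannian manifold $M^{n+1}$ with $n\geq2$, a closed embedded minimal hypersurface that is smooth outside a set of dimension at most $n-7$. Yau \cite{Yau} conjectured that a closed three-manifold contains infinitely many minimal surfaces. For $3\leq n+1\leq7$, infinitely many minimal hypersurfaces were found by Marques--Neves \cite{MN} when the Ricci curvature is positive, by Irie--Marques--Neves \cite{IMN} for generic metrics, and by Song \cite{Song} for all metrics. For $n+1\geq8$, Y.~Li \cite{Li} settled the case of generic metrics. To our knowledge the case of arbitrary metrics has remained open.

If a compact Lie group $G$ acts on $M$ by isometries, one asks for $G$-invariant minimal hypersurfaces. Equivariant min-max constructions were given by Ketover \cite{Ket} for finite groups acting on three-manifolds, and by Liu \cite{Liu} for connected groups. T.~Wang \cite[Theorem 1.1]{W1} built an equivariant Almgren--Pitts theory and obtained one invariant minimal hypersurface when $3\leq n+1\leq 7$, $\Cohom(G)\geq3$, and the non-principal orbits form a submanifold of dimension at most $n-2$. He obtained infinitely many if also ${\rm Ric}_M>0$. Later he removed the condition on the non-principal orbits \cite{W2}, and found infinitely many for generic invariant metrics in all dimensions \cite{W3}. An Allen--Cahn version of the theory is due to Caju--Gaspar--Marx-Kuo \cite{CGM}. For arbitrary metrics the strongest result is that of X.~Li and T.~Wang \cite{LW}, who found infinitely many invariant minimal hypersurfaces provided that
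\begin{equation}\label{Eq:star}
3\leq {\rm codim}(G\cdot x)\leq 7\qquad\text{for all }x\in M.
\end{equation}

The upper bound in \eqref{Eq:star} makes the hypersurfaces smooth. Song's method cuts $M$ along stable minimal hypersurfaces, foliates a collar of the cut by mean convex leaves, and stretches the collar into a cylinder. As observed in \cite{LW}, this construction is not available when the cut is singular. We overcome this difficulty and remove the upper bound.

\begin{theorem}\label{main.thm}
Let $M^{n+1}$ be a closed connected Riemannian manifold, and let $G$ be a compact Lie group acting on $M$ by isometries with $\Cohom(G)\geq3$. Then $M$ contains infinitely many distinct closed embedded $G$-connected $G$-invariant minimal hypersurfaces. Each of them is smooth outside a closed set of Hausdorff dimension at most $n-7$, and this set meets no orbit of codimension at most $7$.
\end{theorem}

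The precise meaning of a minimal hypersurface is given in Definition \ref{Def:min}. Under \eqref{Eq:star} the singular sets are empty, so the infinite existence theorem of \cite{LW} is a special case. We do not treat the refinements in \cite{LW} about homology classes. For the trivial group we obtain the following.

\begin{corollary}\label{Cor:Yau}
Every closed Riemannian manifold $M^{n+1}$ with $n\geq2$ contains infinitely many connected closed embedded minimal hypersurfaces, each smooth outside a closed set of Hausdorff dimension at most $n-7$.
\end{corollary}

\begin{remark}
The hypothesis $\Cohom(G)\geq3$ cannot be weakened. In the round $S^{n+1}$, the only $SO(n+1)$-invariant minimal hypersurface is the equator. In cohomogeneity two there may be none at all. Let $G=\mathbb Z_4\times T^{n-1}$ act on the flat torus $T^2\times T^{n-1}$, where $\mathbb Z_4$ rotates the square torus $T^2$. An invariant minimal hypersurface contains no singular orbit, since all orbits have dimension $n-1$. It would therefore be $\gamma\times T^{n-1}$, where $\gamma$ is a union of disjoint closed geodesics. These are parallel, so $\gamma$ is not invariant under rotation by $\pi/2$.
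\end{remark}

We argue by contradiction and keep the strategy of Song \cite{Song}: cut out a core, attach cylindrical ends, and compare the growth of the widths with the areas that are available. Two steps replace his use of smoothness.

First, instead of a foliation near the singular boundary $\Sigma$ of the core, we construct smooth functions whose Hessians have positive trace on every $n$-plane. Their level sets give smooth mean convex approximations of $\Sigma$, and the functions themselves exclude minimal hypersurfaces near $\Sigma$. They arise as defining functions of the largest $(n,\lambda)$-set, in the sense of White \cite{Wh3}, in a neighborhood of the complement of the core. The construction is modelled on the cores of Harvey--Lawson \cite{HL2} and Harz--Shcherbina--Tomassini \cite{HST}; related uses of mean convexity appear in \cite{Gro,Wh1}. Taking $\lambda>0$ lets us make the approximations converge smoothly along the regular part of $\Sigma$.

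Second, we attach the cylinders to these approximations. The resulting min-max hypersurfaces converge to a varifold that is stationary away from $\sing\Sigma$, and a maximum principle keeps them away from $\Sigma$ altogether. Throughout we use the Allen--Cahn widths of Gaspar--Guaraco \cite{GG}, for which equivariance and boundaries are easy to handle.

\medskip
\paragraph{\bf Outline}
Section \ref{Sec:prelim} contains notation and the regularity theory we quote. In Section \ref{Sec:width} we define and estimate the $(G,p)$-widths. The core is constructed in Section \ref{Sec:core}, and its boundary is approximated in Section \ref{Sec:approx}. Section \ref{Sec:cyl} treats min-max with cylindrical ends, and Section \ref{Sec:proof} proves Theorem \ref{main.thm}. Two technical statements are proved in the appendices.

\section{Preliminary}\label{Sec:prelim}

All manifolds below have dimension $n+1$ and carry an isometric $G$-action whose orbits have codimension at least $3$. We assume $n\geq3$. This is no loss: if $n=2$, replace $(M,G)$ by $(M\times S^1,G\times S^1)$.

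\subsection{Basic notations}
The prefix `$G$-' means $G$-invariant. We use the following notation, and refer to \cite{Sim} for varifolds.
\begin{itemize}
\item $B_r^G(x)$ is the open tube of radius $r$ around $G\cdot x$.
\item A $G$-set is \emph{$G$-connected} if its image in the orbit space is connected. \emph{$G$-components} are defined accordingly.
\item $|\Gamma|$ is the multiplicity one varifold of a hypersurface $\Gamma$, and $\Area(\Gamma)=\mH^n(\Gamma)$. For a varifold $V$, $\|V\|$ is its weight and $\delta V$ its first variation.
\item $P$ denotes a tangent $n$-plane, and $\nabla^P$, $\tr_P$, $\Div_P$ are taken along $P$.
\item $\Per(E;O)$ is the perimeter of $E$ in an open set $O$, and $\Per(E)$ is its total perimeter.
\end{itemize}

\begin{definition}\label{Def:min}
A stationary integral $n$-varifold $V$ is \emph{stable} in an open set $O$ if
\begin{itemize}
\item $\spt\|V\|\cap O$ is a smooth embedded hypersurface outside a relatively closed set of Hausdorff dimension at most $n-7$ (empty if $n\leq6$), and
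\item the second variation of area is nonnegative for normal fields compactly supported in this smooth part.
\end{itemize}
It is \emph{locally stable} if it is stable in a neighborhood of each point. A \emph{minimal $G$-hypersurface} is a nonempty compact $G$-set $\Gamma$ that is the support of a locally stable varifold. Its smooth part is $\reg\Gamma$, and $\sing\Gamma=\Gamma\setminus\reg\Gamma$. We write $\cM$ for the set of $G$-connected minimal $G$-hypersurfaces of $M$.
\end{definition}

\subsection{Regularity and compactness}
We use the following known results.

\begin{theorem}\label{Thm:known}
\leavevmode
\begin{itemize}
\item[(i)] {\rm(Wickramasekera \cite{Wic})} If a stationary integral $n$-varifold in $O$ has an $\mH^{n-1}$-null singular set, and its smooth part has nonnegative second variation, then it is stable in $O$.
\item[(ii)] {\rm(Ilmanen \cite{Ilm}; see also \cite{Wic})} If the supports of two stationary integral $n$-varifolds meet in an $\mH^{n-2}$-null set, then they are disjoint.
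\item[(iii)] {\rm(Schoen--Simon \cite{SS})} If $g_i\to g$ smoothly and $V_i$ are stable in $(O,g_i)$ with bounded mass, then a subsequence converges to a varifold that is stable in $(O,g)$.
\item[(iv)] {\rm(\cite{BW,BCW}; see \cite[Theorem 3.3]{Dey})} Let $\Omega_i$ be sets of bounded perimeter in a closed manifold. Suppose $\partial\Omega_i$ is smooth outside a set of dimension at most $n-7$ and is a stable critical point of $\Per-\mu_i\Vol$, where $\mu_i\to0$. Then a subsequence of $|\partial\Omega_i|$ converges to a stable varifold.
\end{itemize}
\end{theorem}

By a cutoff argument, each component of the smooth part of a locally stable varifold is itself stationary. By (ii) and the monotonicity formula, the closures of these components are disjoint and locally finite. Hence a compactly supported locally stable $G$-varifold has the form $\sum m_i|\Gamma_i|$, where the $\Gamma_i$ are disjoint $G$-connected minimal $G$-hypersurfaces and each $\reg\Gamma_i$ is $G$-connected.

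We say that $V$ has \emph{property $(I_p)$} if, among any $p+1$ disjoint open $G$-sets, there is one in which $V$ is stable. The next lemma is a standard argument; compare \cite{Gua,CGM}.

\begin{lemma}\label{Lem:index}
A stationary integral $G$-varifold with property $(I_p)$ is locally stable.
\end{lemma}

\begin{proof}
Fix $x$. For some $r>0$, $V$ is stable in $B^G_r(x)\setminus \overline{B^G_s(x)}$ for every $s\in(0,r)$, since otherwise we could choose $p+1$ disjoint annuli in which it is not stable. So $V$ is stable in $B_r^G(x)\setminus G\cdot x$. As $\dim G\cdot x\leq n-2$, the monotonicity formula gives $\|V\|(B_s^G(x))\leq Cs^2$. A logarithmic cutoff therefore extends the stability inequality across $G\cdot x$, and Theorem \ref{Thm:known}(i) applies in $B_r^G(x)$.
\end{proof}

We also use the averaging argument of \cite{Liu,W1}. Let $E_0\subset E_1$ and $O$ be $G$-sets with $O$ open. If $E$ minimizes $\Per(\,\cdot\,;O)-\mu\Vol$ among all sets between $E_0$ and $E_1$, then by the co-area formula so does almost every superlevel set of the $G$-average of $1_E$. Thus \emph{such problems have $G$-invariant minimizers}. Away from the obstacles, the boundary of a minimizer has constant mean curvature $\mu$, is stable for this functional, and is smooth outside a set of dimension at most $n-7$.

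\subsection{Maximum principles}
For $\lambda\geq0$ and a smooth function $f$, put
\[
\cL_\lambda f=\min_P\ \tr_P D^2f-\lambda|\nabla f|.
\]
This operator is superadditive and positively homogeneous, and $\cL_\lambda(\chi\circ f)\geq\chi'(f)\,\cL_\lambda f$ when $\chi$ is convex and nondecreasing. We fix a smooth convex $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi'>0$ on $(0,\infty)$.

A closed set $Z$ is a \emph{$\lambda$-set} if $\cL_\lambda f(x)\leq0$ whenever $f|_Z$ has a local maximum at $x$. These are the $(n,\lambda)$-sets of White \cite{Wh3}. Subtracting $\dist(\cdot,x)^4$ makes such a maximum strict. It follows that a Hausdorff limit of $\lambda_i$-sets with $\lambda_i\to\lambda$ is a $\lambda$-set. Testing the first variation with $\nabla\chi(f-c)$, for $c$ just below the maximum, shows that the support of a varifold with mean curvature at most $\lambda$ is a $\lambda$-set. A closed set whose boundary is a $\lambda$-set is a $\lambda$-set.

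If $\nabla f(x)\neq0$ and $\tr_{\nabla f^\perp}D^2f>\lambda|\nabla f|$ at $x$, then $\cL_\lambda\big(f+\Lambda(f-f(x))^2\big)>0$ at $x$ for large $\Lambda$. So at a local maximum of $f$ on a $\lambda$-set where $\nabla f\neq 0$,
\begin{equation}\label{Eq:mp}
\tr_{\nabla f^\perp}D^2f\leq\lambda|\nabla f|.
\end{equation}

The following proposition is proved in Appendix \ref{App:mp}.

\begin{proposition}\label{Prop:mp}
Let $D$ be an open subset of a closed manifold. Suppose $\Sigma=\partial D$ is a minimal hypersurface, and $D$ lies on exactly one side of each point of $\reg\Sigma$. Let $V$ be an $n$-varifold of finite mass, supported in $\overline D$ and integral in $D$. Suppose $\delta V(X)\geq0$ for every vector field $X$ that vanishes near $\sing\Sigma$ and points weakly into $D$ along $\reg\Sigma$. Then the support of $V\llcorner D$ is a compact subset of $D$.
\end{proposition}

\section{Equivariant Min-max Theory and $(G,p)$-Widths}\label{Sec:width}

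\subsection{The widths}
Let $N$ be a compact $G$-manifold with smooth, possibly empty, boundary. Let $W$ be a smooth even function with $W(u)=(1-u^2)^2/4$ for $|u|\leq2$, and with $W''$ between two positive constants for $|u|\geq2$. Put $\HH(t)=\tanh(t/\sqrt2)$ and $\sigma=\int_\R\HH'^2$, so that $\HH'^2=2W(\HH)$. Define
\[
e_\eps(u)=\frac1\sigma\Big(\frac{\eps}2|\nabla u|^2+\frac{W(u)}\eps\Big),\qquad E_\eps(u;N)=\int_Ne_\eps(u).
\]

Let $H^1_G(N)$ be the space of $G$-invariant $H^1$ functions. For a compact set $\cX=-\cX$ in $H^1_G(N)$, let $\Ind\cX$ be its $\mathbb Z_2$-cohomological index \cite{FR}, with $\Ind\cX=\infty$ if $0\in\cX$. The sphere $S^p$ has index $p+1$. The index does not decrease under odd continuous maps, and it drops by at most one on intersecting with the kernel of a bounded linear functional. Following \cite{GG,CGM}, we set
\[
c_\eps(p,N)=\inf_{\Ind\cX\geq p+1}\ \max_{u\in\cX}E_\eps(u;N),\qquad \omega^G_p(N)=\liminf_{\eps\to0}c_\eps(p,N).
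\]

\begin{theorem}\label{Thm:minmax}
Suppose $\omega^G_p(N)<\infty$. Then there are $\eps_k\to0$, smooth $G$-invariant solutions $u_k$ of $\eps_k^2\Delta u_k=W'(u_k)$ with Neumann boundary condition, and a stationary integral $G$-varifold $V$ in $\Int N$, such that:
\begin{itemize}
\item[(i)] $E_{\eps_k}(u_k;N)\to\omega_p^G(N)$, and $e_{\eps_k}(u_k)\,d\!\Vol\to\|V\|$ as Radon measures in $\Int N$;
\item[(ii)] $V$ has property $(I_p)$, and so is locally stable;
\item[(iii)] on $\Int N\setminus\spt\|V\|$, $u_k$ converges to a locally constant $G$-invariant function $u_\infty$ with values $\pm1$. The multiplicity of $V$ is even at each smooth point on whose two sides $u_\infty$ takes the same value.
\end{itemize}
\end{theorem}

\begin{proof}
On $H^1_G(N)$ the functional $E_\eps$ is even, coercive and $C^2$, satisfies the Palais--Smale condition, and has Fredholm Hessians. Along a sequence $\eps_k$ realizing the lower limit, $c_{\eps_k}(p,N)<E_{\eps_k}(0;N)$. Ghoussoub's theorem for cohomological families \cite{Gho}, in the form used in \cite[Section 3]{GG}, then gives a critical point $u_k$ at level $c_{\eps_k}(p,N)$ with Morse index at most $p$ in $H^1_G(N)$. By symmetric criticality $u_k$ solves the Neumann problem, and $|u_k|\leq1$ by the maximum principle. The existence of $V$ with (i) and (iii), along a subsequence, is the theorem of Hutchinson--Tonegawa \cite{HT}; see \cite{Gua} for the Riemannian setting.

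If a test function $\phi$ has negative second variation at $u_k$, then so does the invariant function $(\int_G\phi^2\circ\gamma\,d\gamma)^{1/2}$. Hence, given $p+1$ disjoint open $G$-sets, $u_k$ is stable with respect to all test functions in one of them. Along a subsequence this is always the same set, and $V$ is stable there by Tonegawa--Wickramasekera \cite{TW,Gua}.
\end{proof}

\subsection{Upper and lower bounds}
The next proof uses the distance to the complex roots of a polynomial, as in \cite{GG}.

\begin{lemma}\label{Lem:upper}
Let $O_1,\dots,O_m$ be disjoint open $G$-subsets of $N$. Let $f_i$ be a bounded locally Lipschitz $G$-function on $O_i$ with $|\nabla f_i|\leq1$ and $\Vol(f_i^{-1}(I))\leq a|I|$ for every interval $I$. Let $d\geq0$ be a $1$-Lipschitz $G$-function on $N$ that vanishes outside $\bigcup O_i$ and satisfies $\Vol\{d<t\}\leq2bt+o(t)$ as $t\to0$. Then $\omega_p^G(N)\leq ap+b$ for all $p$.
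\end{lemma}

\begin{proof}
Add constants so that the $f_i$ have disjoint ranges, and let $f=f_i$ on $O_i$. Then $f$ pushes the volume forward to a measure of density at most $a$. For a nonzero real polynomial $q$ of degree at most $p$, with set of roots $R_q\subset\mathbb C$, put
\[
u_q=\sgn(q\circ f)\,\HH(\rho_q/\eps),\qquad \rho_q=\min\{\dist(f,R_q),\,d,\,1\}
\]
on $\bigcup O_i$, and $u_q=0$ elsewhere. This function is Lipschitz and $G$-invariant. It is odd in $q$, and by Hurwitz's theorem it is continuous in $q$ with values in $L^2$. Since $|\nabla\rho_q|\leq1$ and $\HH'$ is even and decreasing on $[0,\infty)$,
\[
\sigma\eps\, e_\eps(u_q)\leq\HH'\Big(\frac{\rho_q}\eps\Big)^2\leq\sum_{z\in R_q}\HH'\Big(\frac{f-{\rm Re}\,z}\eps\Big)^2+\HH'\Big(\frac d\eps\Big)^2+\HH'\Big(\frac1\eps\Big)^2
\]
almost everywhere. Integration gives $E_\eps(u_q;N)\leq ap+b+o(1)$ as $\eps\to0$, uniformly in $q$.

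Now apply the Neumann heat semigroup for a short time. It maps $L^2$ continuously into $H^1$, does not increase the Dirichlet energy, and changes the potential term uniformly little. We obtain an odd continuous map $S^p\to H^1_G(N)$ with energy at most $ap+b+o(1)$.
\end{proof}

Let $N$ be closed and $a>0$. Since orbits have codimension at least $2$, we can cover $N$ by finitely many tubes $B_i=B^G_{r_i}(x_i)$ such that $\partial B_t^G(x_i)$ is smooth with area at most $a$ for all $0<t\leq r_i$. Take
\begin{equation}\label{Eq:tubes}
O_i=B_i\setminus\bigcup_{k<i}\overline{B_k},\qquad f_i=\dist(\cdot,G\cdot x_i),\qquad d=\dist\Big(\cdot,\bigcup\partial B_i\Big).
\end{equation}
Lemma \ref{Lem:upper} shows that for every $a>0$ there is $b(a)$ with
\begin{equation}\label{Eq:sublinear}
\omega_p^G(N)\leq ap+b(a)\qquad\text{for all }p.
\end{equation}

Let $I^G(N)$ be the least perimeter in $\Int N$ of a $G$-set of volume $\Vol(N)/2$. It is positive if $N$ is $G$-connected.

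\begin{lemma}\label{Lem:lower}
Let $N_1,N_2\subset N$ be compact $G$-domains with smooth boundary. Then $\omega_p^G(N_1)\leq\omega_p^G(N)$. Moreover, if $g,g'$ are $G$-metrics on $N$ and $\kappa>0$ is such that
\[
E^{g'}_\eps(u;N)\geq E^g_\eps(u;N_1)+\kappa E^g_\eps(u;N_2)\qquad\text{for all }u,\ \eps,
\]
then $\omega^G_{p+1}(N,g')\geq\omega_p^G(N_1,g)+\kappa I^G(N_2,g)$.
\end{lemma}

\begin{proof}
Restriction to $N_1$ is odd and continuous, which gives the first claim. If $\Ind\cX\geq p+2$, then the functions in $\cX$ with mean zero on $(N_2,g)$ form a set of index at least $p+1$. One of them has $E^g_\eps(u;N_1)\geq c_\eps(p,N_1)$. By the Modica--Mortola compactness theorem and lower bound \cite{Mod}, invariant functions with mean zero on $N_2$ satisfy $E^g_\eps(u;N_2)\geq I^G(N_2,g)-o(1)$ as $\eps\to0$.
\end{proof}

\section{The Core}\label{Sec:core}

From now on we assume, for a contradiction, that \emph{$\cM$ is finite}. This section is a variational form of the cutting procedure in \cite{Song}.

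\subsection{Domains and sides}
Let $T$ be a union of pairwise disjoint members of $\cM$. For a small ball $B$, the set $B\setminus\sing T$ is connected and simply connected, by general position. So there are exactly two locally constant functions $B\setminus T\to\{\pm1\}$ that change sign across $\reg T$. Their germs form a Riemannian double cover $\wM\to M$, possibly disconnected, on which $G$ acts by isometries. The germs with value $+1$ at points outside $T$ form a $G$-invariant copy of $M\setminus T$ in $\wM$. This copy lies on exactly one side of each smooth point of the preimage of $T$.

A \emph{domain} is a $G$-component $D$ of $M\setminus T$ for some such $T$. We regard $D$ as a subset of $\wM$, and take its boundary and perimeter there. The \emph{sides} of a member $\Gamma\subset T$ are the $G$-components of its preimage. There are either two sides of area $\Area(\Gamma)$, or one of area $2\Area(\Gamma)$. The boundary $\partial D$ is a disjoint union of sides, which we call the sides of $D$.

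A side $\Sigma$ of $D$ is \emph{contracting} if it has a neighborhood $O$ such that
\[
\Per(D)\leq\Per(D\setminus E)\qquad\text{for all }E\subset D\cap O.
\]
This condition involves only a neighborhood of $\Gamma$, so it does not depend on the rest of $T$.

\begin{lemma}\label{Lem:alt}
Let $D$ be a domain and $\partial D=\Sigma_0\sqcup\Sigma_1$, where $\Sigma_0,\Sigma_1$ are unions of sides. Then one of the following holds:
\begin{itemize}
\item[(a)] $D$ contains a member of $\cM$ all of whose sides are contracting;
\item[(b)] all sides in $\Sigma_0$ are contracting;
\item[(c)] all sides in $\Sigma_1$ are contracting, and $\Area(\Sigma_1)<\Area(\Sigma_0)$.
\end{itemize}
\end{lemma}

\begin{proof}
For $E\subset D$, let $J(E)$ be the mass of the mod $2$ cycle $\Sigma_0+\partial E$. Equivalently, $J(E)=\Per(E\cup E_0;O)$, where $O$ is a small $G$-neighborhood of $\overline D$ and $E_0$ is the part of $O\setminus D$ near $\Sigma_0$. If $\emptyset$ minimizes $J$, then (b) holds. If $D$ minimizes $J$ and $\emptyset$ does not, then (c) holds.

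Otherwise a $G$-invariant minimizer $E$ has nonempty boundary in $D$, since $D$ is $G$-connected. This boundary is locally stable. The flow of a vector field as in Proposition \ref{Prop:mp} preserves the class of competitors for positive times. So that proposition applies to $|\Sigma_0+\partial E|$, and $\partial E\cap D$ is compact. Its $G$-components belong to $\cM$, and their sides are contracting because $E$ is a minimizer.
\end{proof}

\subsection{Construction of the core}

\begin{proposition}\label{Prop:core}
There is a domain $U$, possibly $M$ itself, with the following properties.
\begin{itemize}
\item[(i)] All sides of $U$ are contracting.
\item[(ii)] Any two members of $\cM$ contained in $U$ intersect.
\item[(iii)] Suppose $U\neq M$, and let $A$ be the largest area of a side of $U$. To each $\Gamma\in\cM$ contained in $U$ one can assign $a(\Gamma)\in\{\Area(\Gamma),2\Area(\Gamma)\}$ with $a(\Gamma)>A$. If $a(\Gamma)=2\Area(\Gamma)$, then a single $G$-component of $U\setminus\Gamma$ lies on both sides of every point of $\reg\Gamma$.
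\end{itemize}
\end{proposition}

\begin{proof}
Among the domains satisfying (i), which include $M$, choose $U$ containing the fewest members of $\cM$. No member contained in $U$ has all its sides contracting, since cutting along it would give a domain satisfying (i) with fewer members. Hence alternative (a) of Lemma \ref{Lem:alt} never occurs in $U$.

We claim that no member $\Gamma\subset U$ has even one contracting side $\Sigma_+$. If it does, let $D$ be the $G$-component of $U\setminus\Gamma$ having $\Sigma_+$ as a side. By the choice of $U$, $D$ has a side $\Sigma_-$ that is not contracting. This must be the other side of $\Gamma$, so it has the same area as $\Sigma_+$. With $\Sigma_0=\Sigma_-$, both (b) and (c) fail, which proves the claim.

If $\Gamma_1,\Gamma_2\subset U$ were disjoint, a path in $U$ between them would give a $G$-component $D$ of $U\setminus(\Gamma_1\cup\Gamma_2)$ adjacent to both. Let $\Sigma_0$ consist of the sides of $D$ over $\Gamma_1$. By the claim, (b) and (c) both fail. This proves (ii).

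For (iii), let $D$ be the $G$-component of $U\setminus\Gamma$ adjacent to a side of $U$ of area $A$. It is also adjacent to $\Gamma$, because $U$ is $G$-connected. Let $\Sigma_0$ consist of the sides of $D$ over $\Gamma$. By the claim, (c) holds, and we set $a(\Gamma)=\Area(\Sigma_0)>\Area(\Sigma_1)\geq A$.
\end{proof}

\section{Mean Convex Approximation of the Core}\label{Sec:approx}

In this section and the next we assume $U\neq M$ and work in $\wM$. Put
\[
\Sigma=\partial U,\qquad K=\wM\setminus U,\qquad K^t=\{x:\dist(x,K)\leq t\}.
\]
By Proposition \ref{Prop:core}(i) and the finiteness of $\cM$, we can fix $\delta_0>0$ such that:
\begin{itemize}
\item[(K1)] $\Per(K)\leq\Per(E)$ whenever $K\subset E\subset K^{2\delta_0}$;
\item[(K2)] $U\cap K^{2\delta_0}$ contains no member of $\cM$;
\item[(K3)] every component of $U$ has a point outside $K^{2\delta_0}$.
\end{itemize}
Cover $\sing\Sigma$ by finitely many small balls of small total boundary area, and add to $K$ these balls and a thin normal collar over the rest of $\Sigma$. This shows:
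\begin{itemize}
\item[(K4)] for every $\eps>0$, $K$ has a neighborhood $E\subset K^\eps$ with $\Per(E)\leq\Per(K)+\eps$.
\end{itemize}

We say that sets $E_i\supset K$ converge to $K$ \emph{smoothly along $\reg\Sigma$} if each point of $\reg\Sigma$ has a neighborhood in which, for large $i$, $E_i$ is the region bounded by a normal graph over $\Sigma$, and these graphs tend to zero smoothly. Our aim is the following.

\begin{proposition}\label{Prop:approx}
There are $\delta\in(0,\delta_0)$, smooth $G$-functions $F_j$ on $\wM$, and regular values $\eta_j$ of $F_j$, such that the sets
\[
K_j=Q\cap\{F_j\leq\eta_j\},\qquad\text{where }Q=K^\delta,
\]
have the following properties.
\begin{itemize}
\item[(i)] $K\subset \Int K_j$ and $K_j\subset K^{1/j}\cap\Int Q$. In particular, $\Sigma_j=\partial K_j$ is smooth.
\item[(ii)] $\cL_0F_j>0$ on $Q\setminus\Int K_j$.
\item[(iii)] $K_j\to K$ smoothly along $\reg\Sigma$, and $\Area(\Sigma_j)\to\Area(\Sigma)$.
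\item[(iv)] The largest area $A_j$ of a $G$-component of $\Sigma_j$ tends to $A$.
\end{itemize}
\end{proposition}

\subsection{Defining functions}
Given a compact $G$-set $Q$ and $\lambda\geq0$, let $\cP_\lambda$ be the set of smooth functions $f\geq0$ on $\wM$ with $\cL_\lambda f>0$ on $Q\cap\{f>0\}$. At a zero of such a function, $\nabla f=0$ and $D^2f\geq0$. Hence $\cL_\lambda f\geq0$ on all of $Q$. It follows that $\cP_\lambda$ is closed under positive multiples, smoothly convergent series and averaging over $G$. Also $\cP_\lambda\subset\cP_0$.

\begin{lemma}\label{Lem:bump}
Let $f\in\cP_\lambda$, and let $\phi$ be smooth on an open set $O$ with $\cL_\lambda\phi>0$. Let $\zeta\in C_c^\infty(O;[0,1])$ equal $1$ near $\{x\in O\cap Q:f(x)=0,\ \phi(x)\geq0\}$. Then $f+\eps\zeta\chi(\phi)\in\cP_\lambda$ for small $\eps>0$.
\end{lemma}

\begin{proof}
Consider the points of $Q\cap\spt\zeta\cap\{\phi\geq0\}$ near which $\zeta$ is not identically $1$. They form a compact set on which $f>0$. There $\cL_\lambda f$ has a positive lower bound, which absorbs the perturbation. Near any other point of $Q$, the function $\zeta\chi(\phi)$ equals $0$ or $\chi(\phi)$, and $\cL_\lambda\chi(\phi)\geq\chi'(\phi)\cL_\lambda\phi$.
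\end{proof}

\begin{lemma}\label{Lem:hull}
There is a largest $\lambda$-set $Z_\lambda$ contained in $Q$. Every member of $\cP_\lambda$ vanishes on $Z_\lambda$, and there is a $G$-invariant $f_\lambda\in\cP_\lambda$ with $Q\cap\{f_\lambda=0\}=Z_\lambda$.
\end{lemma}

\begin{proof}
Let $Z$ be the common zero set of $\cP_\lambda$ in $Q$. It is $G$-invariant. Countably many of the open sets $\{f>0\}$, $f\in\cP_\lambda$, cover $Q\setminus Z$. Summing the corresponding functions with small coefficients and averaging gives an invariant $f_\lambda\in\cP_\lambda$ whose zero set in $Q$ is $Z$. A member of $\cP_\lambda$ cannot have a positive maximum on a $\lambda$-set in $Q$, so $Z$ contains every such set.

Suppose $Z$ is not a $\lambda$-set. Then some $\phi|_Z$ has a strict local maximum at a point $x$ where $\cL_\lambda\phi>0$. After adding a constant we may assume that $\phi(x)>0$ and that, for a small ball $O$ around $x$, we have $\cL_\lambda\phi>0$ on $O$ and $Z\cap O\cap\{\phi\geq0\}$ is compact. Lemma \ref{Lem:bump} applied to $f_\lambda$ gives a member of $\cP_\lambda$ that is positive at $x\in Z$, a contradiction.
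\end{proof}

The sets $Z_\lambda$ increase with $\lambda$. Since $\lambda$-sets are closed under limits,
\begin{equation}\label{Eq:right}
\bigcap_{\mu>\lambda}Z_\mu=Z_\lambda.
\end{equation}

\subsection{Regularity of $Z_\lambda$}
We study $Z_\lambda$ by enclosing it in hypersurfaces of slightly larger constant mean curvature.

\begin{lemma}\label{Lem:envelope}
For each $t\in(0,\delta_0)$ there is $\delta(t)\in(0,t)$ with the following property. Let $0\leq\lambda<\mu<\delta(t)$, and let $Z$ be a $G$-invariant $\lambda$-set with $K\subset Z\subset K^{\delta(t)}$. Then there is a compact $G$-set $\Omega$ with
\[
Z\subset\Int\Omega,\qquad\Omega\subset K^t,\qquad\Per(\Omega)\leq\Per(K)+t,
\]
which minimizes $\Per-\mu\Vol$ in a neighborhood of $\partial\Omega$.
\end{lemma}

\begin{proof}
It suffices to consider sequences $\lambda_i<\mu_i\to0$ and $Z_i\subset K^{\delta_i}$ with $\delta_i\to0$, and to find $\Omega_i$ for large $i$. Choose $0<r_i<\delta_i$ with $\lambda_i+C_0r_i<\mu_i$, where $C_0$ is the constant of Lemma \ref{Lem:dist}. Let $\Omega_i$ be a $G$-invariant minimizer of $\Per-\mu_i\Vol$ among the sets between $\{\dist(\cdot,Z_i)\leq r_i/2\}$ and $K^{\delta_0}$. By Lemma \ref{Lem:dist}, $\Omega_i$ contains $\{\dist(\cdot,Z_i)<r_i\}$. So its boundary does not touch the inner obstacle.

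Comparison with the sets in (K4) gives $\limsup\Per(\Omega_i)\leq\Per(K)$. Any $L^1$ limit $\Omega_\infty$ is a $G$-set between $K$ and $K^{\delta_0}$ with $\Per(\Omega_\infty)\leq\Per(K)$. By (K1) it minimizes perimeter among the sets between $K$ and $K^{2\delta_0}$. Proposition \ref{Prop:mp} shows that $\partial\Omega_\infty\cap U$ is compact, so it is empty by (K2). Then $\Omega_\infty=K$ by (K3). Thus $\Vol(\Omega_i\setminus K)\to0$.

Near $\{\dist(\cdot,K)=t\}$ the sets $\Omega_i$ are unconstrained minimizers. By the volume density estimate, they avoid a neighborhood of this level set for large $i$. The part $\Omega_i'$ of $\Omega_i$ beyond it has small volume. If that volume were positive, the isoperimetric inequality would give $\Per(\Omega_i')>\mu_i\Vol(\Omega_i')$, and removing $\Omega_i'$ would lower the functional. Hence $\Omega_i\subset K^t$, and the outer obstacle is not touched either.
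\end{proof}

We now fix $\delta=\delta(\delta_0/2)$ and $Q=K^\delta$.

\begin{lemma}\label{Lem:Z}
We have $Z_0=K$. As $\lambda\downarrow0$, $Z_\lambda\to K$ in the Hausdorff distance and smoothly along $\reg\Sigma$. Over any compact subset of $\reg\Sigma$, the graph $\partial Z_\lambda$ has constant mean curvature $\lambda$ for small $\lambda>0$, with mean curvature vector pointing into $Z_\lambda$.
\end{lemma}

\begin{proof}
Since $\partial K$ is stationary, $K$ is a $0$-set and $K\subset Z_0$. Apply Lemma \ref{Lem:envelope} to $Z_0$ with $t=\delta_0/2$ and $\mu_i\to0$. This gives sets $Z_0\subset\Omega_i\subset K^{\delta_0/2}$. By Theorem \ref{Thm:known}(iv), a subsequence of $|\partial\Omega_i|$ converges to a stable $G$-varifold supported in $\overline U\cap K^{\delta_0/2}$. By Proposition \ref{Prop:mp} and (K2), it is supported in $\Sigma$. The monotonicity formula then shows that $\partial\Omega_i$ eventually avoids any given compact subset of $U$. By (K3), each $x\in U$ is joined by a path in $U$ to a point outside $K^{2\delta_0}$, so $x\notin\Omega_i$ for large $i$. Hence $Z_0=K$, and $Z_\lambda\to K$ in the Hausdorff distance by \eqref{Eq:right}.

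For small $\lambda>0$ and $\mu\in(\lambda,2\lambda)$, we may therefore apply Lemma \ref{Lem:envelope} to $Z_\lambda$ with some $t=t(\lambda)$ that tends to $0$ with $\lambda$. Call the resulting set $\Omega_{\lambda,\mu}$. As $\lambda\to0$, these sets converge to $K$ and their perimeters converge to $\Per(K)$, uniformly in $\mu$. So $|\partial\Omega_{\lambda,\mu}|\to|\Sigma|$. The mean curvatures are constant and tend to zero. By Allard's theorem \cite{All} and elliptic regularity, the convergence is smooth along $\reg\Sigma$, uniformly in $\mu$.

For small $\lambda$, $\Omega_{\lambda,\mu}$ is a $\mu$-set contained in $Q$. Therefore
\[
Z_\lambda\subset\Omega_{\lambda,\mu}\subset Z_\mu .
\]
By \eqref{Eq:right}, $\Omega_{\lambda,\mu}\to Z_\lambda$ as $\mu\downarrow\lambda$. The graphical estimates and the mean curvature equation pass to this limit.
\end{proof}

\subsection{Proof of Proposition \ref{Prop:approx}}
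Exhaust $\reg\Sigma$ by compact $G$-sets $R_j$, and fix $j$. By Lemma \ref{Lem:Z}, choose $\lambda\in(0,1/j)$ so small that $Z_\lambda$ lies in the interior of $K^{1/j}\cap Q$, and $\partial Z_\lambda$ is a graph of $C^j$-norm less than $1/j$ over a neighborhood of $R_j$. Let $S$ be the part of this graph over $R_j$.

Let $\rho$ be the signed distance to $\partial Z_\lambda$ near $S$, positive outside $Z_\lambda$. On $S$ we have $\tr_{\nabla\rho^\perp}D^2\rho=\lambda>0$. So for large $\Lambda$, the function $\psi=\rho+\Lambda\rho^2$ satisfies $\cL_0\psi>0$ on the closure of a small open $G$-neighborhood $O\subset Q$ of $S$. We take $O$ so small that $\psi$ is an increasing function of $\rho$ there and $Z_\lambda\cap O=\{\psi\leq0\}$. Choose invariant $\xi,\zeta\in C_c^\infty(O;[0,1])$ with $\xi=1$ near $S$ and $\zeta=1$ near $\spt\xi$. For small $\kappa>0$, the function
\[
\phi=\psi+\kappa(2\xi-1)
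\]
satisfies $\cL_0\phi>0$ on $O$, and $Z_\lambda\cap\{\phi\geq0\}\subset\spt\xi$. By Lemma \ref{Lem:bump},
\[
F_j=f_\lambda+\eps\zeta\chi(\phi)\in\cP_0
\]
for some $\eps>0$. Let $\eta_j\in(0,\eps\chi(\kappa))$ be a small regular value of $F_j$.

By Lemma \ref{Lem:hull}, $F_j=0$ on $K$, so $K\subset\Int K_j$. We have $K_j\setminus Z_\lambda\subset Q\cap\{0<f_\lambda\leq\eta_j\}$ and $Z_\lambda\setminus K_j\subset\spt\xi\cap\{-\kappa<\psi\leq0\}$. So if $\kappa$ and then $\eta_j$ are small, $K_j$ differs from $Z_\lambda$ only arbitrarily close to $\partial Z_\lambda$. This gives (i), and (ii) holds because $F_j\in\cP_0$.

Where $\xi=1$, we have $F_j\geq\eps\chi(\kappa)>\eta_j$ outside $Z_\lambda$, and $F_j=\eps\chi(\psi+\kappa)$ on $Z_\lambda$. There $K_j=\{\psi\leq-\kappa'\}$ for some $\kappa'\in(0,\kappa)$. Thus near $S$ the boundary $\Sigma_j$ is a parallel hypersurface of $\partial Z_\lambda$, as close to it as we wish. This gives the smooth convergence in (iii).

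For the areas, let $Y=\nabla F_j/(|\nabla F_j|^2+\tau^2)^{1/2}$ with $\tau>0$. Its divergence is a positive multiple of a convex combination of $\Delta F_j$ and $\tr_{\nabla F_j^\perp}D^2F_j$. Both are positive where $\cL_0F_j>0$. Applying the divergence theorem on $E\setminus K_j$ and letting $\tau\to0$, we get $\Area(\Sigma_j)\leq\Per(E)$ whenever $K_j\subset E\subset Q$. With (K4) this gives $\limsup\Area(\Sigma_j)\leq\Area(\Sigma)$, and the reverse inequality follows from the smooth convergence.

Finally, each $G$-component of $\Sigma_j$ lies near a single side of $U$, and the smooth part of each side is $G$-connected. So (iv) follows from (iii). \qed

\section{Min-max with Cylindrical Ends}\label{Sec:cyl}

\subsection{Attaching the ends}
Let $U_j=\wM\setminus K_j$. Near $\Sigma_j$ write $g=ds^2+g_s$, where $s$ is the signed distance to $\Sigma_j$, positive in $K_j$. By Proposition \ref{Prop:approx}(ii), the area element of $g_s$ has negative derivative in $s$ for $|s|$ small.

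Let $\beta=\beta_j\in(0,1/j)$ be small. Choose a smooth, concave, nondecreasing function $\tau$ with $\tau(s)=s$ for $s\leq0$ and $\tau$ constant for $s\geq\beta$. Put $\ell(s)=e^{-1/s}$ for $s>0$ and $\ell(s)=0$ for $s\leq 0$. Define
\[
\widehat U_j=U_j\cup\big(\Sigma_j\times[0,\infty)\big),\qquad
h_j=\begin{cases}g&\text{on }U_j,\\ ds^2+e^{-2\beta\ell(s)}g_{\tau(s)}&\text{on the end }\{s\geq0\}.\end{cases}
\]
This is a smooth $G$-manifold of bounded geometry. For $s\geq0$ we have $s\tau'(s)\leq\tau(s)\leq\beta$ and $s\ell'(s)\leq1$. So if $\beta_j$ is small enough in terms of $\Sigma_j$, the following hold on the end.
\begin{itemize}
\item[(E1)] $\tr_{\nabla s^\perp}D^2s<0$.
\item[(E2)] $s\,|\tr_PD^2s|\leq1/j$ for all $P$.
\item[(E3)] The area of each $G$-component of a slice $\{s=c\}$ decreases in $c$, by at most $1/j$ in total.
\end{itemize}
Let $N_{j,L}=U_j\cup(\Sigma_j\times[0,L])$. By Lemma \ref{Lem:lower}, the limit $\omega_{p,j}=\lim_{L\to\infty}\omega_p^G(N_{j,L})$ exists and is monotone.

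\begin{lemma}\label{Lem:growth}
There is a constant $b$ such that, for all large $j$ and all $p$,
\[
\omega_{p,j}\leq pA_j+b,\qquad\omega_{p+1,j}\geq\omega_{p,j}+A_j-1/j.
\]
\end{lemma}

\begin{proof}
Take the data \eqref{Eq:tubes} on $\wM$ with $a=A/2$. Apply Lemma \ref{Lem:upper} to the sets $O_i\cap U_j$ with the functions $f_i$, together with the $G$-components of $\Sigma_j\times(0,L]$ with the function $s$. Let $d$ be the $g$-distance to $\Sigma_j\cup\bigcup\partial B_i$ on $U_j$, and $d=s$ on the end. By (E3) and Proposition \ref{Prop:approx}, the first inequality holds with $b=\sum\Area(\partial B_i)+\sup_j\Area(\Sigma_j)$.

Let $\Sigma'$ be a $G$-component of $\Sigma_j$ of area $A_j$, and let $N_2=\Sigma'\times[L,L+L']$ with $L\geq1$. Lemma \ref{Lem:lower} gives $\omega_{p+1,j}\geq\omega_p^G(N_{j,L})+I^G(N_2)$. It remains to show that $\liminf_{L'\to\infty}I^G(N_2)\geq A_j-1/j$.

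The slices of $N_2$ are homothetic, with scale factors between $e^{-\beta}$ and $1$. Let $E\subset N_2$ be a $G$-set of half the volume and of perimeter at most $A_j$, and let $v(s)$ be the fraction of the slice at $s$ that lies in $E$. Since $\Sigma'$ is $G$-connected, the isoperimetric inequality on the slices gives $\int\min\{v,1-v\}\,ds\leq C$, with $C$ independent of $L'$. By the volume constraint, both $\{v\leq1/2\}$ and $\{v>1/2\}$ have measure at least $L'/C$ for large $L'$, after enlarging $C$. So there is a slice with $v\leq C^2/L'$, and another with $v\geq1-C^2/L'$. Hence all but a fraction $2C^2/L'$ of the lines in the $s$-direction cross the boundary of $E$. By (E3), the perimeter of $E$ is at least $(1-2C^2/L')(A_j-1/j)$.
\end{proof}

Passing to a diagonal subsequence, we may assume that $\omega_{p,j}\to\widehat\omega_p$ for every $p$. Then
\begin{equation}\label{Eq:growth}
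\widehat\omega_p\leq pA+b,\qquad\widehat\omega_{p+1}\geq\widehat\omega_p+A.
\end{equation}

\subsection{Confinement of the min-max hypersurfaces}

\begin{proposition}\label{Prop:confine}
If $\widehat\omega_p>0$, then $\widehat\omega_p$ is an integer multiple of $a(\Gamma)$ for some $\Gamma\in\cM$ contained in $U$.
\end{proposition}

\begin{proof}
Let $L=L_j$ be large, and in particular such that $\omega_p^G(N_{j,L})\geq\omega_{p,j}-1/j$. Let $S_j$ and $u_k$ be the varifold and the solutions given by Theorem \ref{Thm:minmax} on $N_{j,L}$. The masses of the $S_j$ are bounded independently of $j$ and $L$.

\medskip
\noindent{\bf Step 1.} \emph{No nonempty relatively open and closed subset $C$ of $\spt\|S_j\|$ is contained in $(Q\cap U_j)\cup\{s\geq0\}$.}

Suppose $C$ meets $U_j$. We have $F_j>\eta_j$ on $Q\cap U_j$ and $F_j=\eta_j$ on $\Sigma_j$. So the maximum of $F_j$ on the compact set $C\cap\overline{U_j}$ is attained in $U_j$. This is impossible, because $\spt\|S_j\|$ is a $0$-set and $\cL_0F_j>0$ there. If $C$ does not meet $U_j$, then $-s$ attains its maximum on $C$, and (E1) contradicts \eqref{Eq:mp}.

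\medskip
\noindent{\bf Step 2.} \emph{If $L$ is large, then $S_j$ has compact support in $\Int N_{j,L}$ and its mass is $\omega_p^G(N_{j,L})$.}

By the monotonicity formula and the bounded geometry of $\widehat U_j$, each unit ball in $\Int N_{j,L}$ centered on $\spt\|S_j\|$ carries mass at least a positive constant independent of $L$. So for large $L$, the support misses a slice $\{s=c\}$ with $1<c<L-1$. By Step 1, it misses $\{s\geq c\}$.

We must show that no energy concentrates on $\partial N_{j,L}$. Write $e=e_{\eps_k}(u_k)$. The tensor $\mathsf T=e\,h_j-\sigma^{-1}\eps_k\,du_k\otimes du_k$ is divergence free. Let $X=\vartheta(s)\partial_s$, where $\vartheta$ increases from $0$ for $s\leq c$ to $1$ for $s\geq c+1/2$. For $s\geq1$ the metric is a warped product. With $\nabla^\top$ the gradient along slices,
\[
\langle\mathsf T,\nabla X\rangle=\vartheta'\big(e-\sigma^{-1}\eps_k|\partial_su_k|^2\big)-\vartheta\beta\ell'\big(ne-\sigma^{-1}\eps_k|\nabla^\top u_k|^2\big).
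\]
By the Neumann condition, the integral of the left side is $\int_{\partial N_{j,L}}e\geq0$. Since $\sigma^{-1}\eps_k|\nabla u_k|^2\leq2e$, we obtain
\[
(n-2)\beta\int\vartheta\ell'e\leq\int\vartheta'e\longrightarrow0\qquad\text{as }k\to\infty,
\]
using Theorem \ref{Thm:minmax}(i). As $n\geq3$ and $\ell'>0$, the energy in $\{s\geq c+1/2\}$ tends to zero. This proves Step 2.

\medskip
\noindent{\bf Step 3.} Define a varifold $V_j$ in $\wM$ by keeping $S_j$ on $U_j$, and pushing its part on the end forward by the map $((x,s),P)\mapsto(x,T_x\Sigma_j)$. A subsequence converges to a varifold $V$ supported in $\overline U$. It is integral in $U$ by Allard's compactness theorem. We claim that \emph{$V$ is stationary in $\wM\setminus\sing\Sigma$.}

Test the stationarity of $S_j$ with smooth approximations of $\max\{s,0\}\,\partial_s$. By rectifiability, $\nabla^Ps=0$ almost everywhere on $\{s=0\}$. So (E2) gives
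\begin{equation}\label{Eq:tilt}
\int_{\{s\geq0\}}|\nabla^Ps|^2\,dS_j\leq\int_{\{s\geq0\}}s\,|\tr_PD^2s|\,dS_j\leq\frac Cj.
\end{equation}

Let $X$ be a vector field on $\wM$ that vanishes near $\sing\Sigma$. Near $\spt X$, $\Sigma_j$ converges smoothly to $\Sigma$, so its Fermi coordinates obey bounds independent of $j$. Write $X=X^\top+\xi\,\partial_s$ in these coordinates. Define a smooth vector field on $\widehat U_j$ by $X_j=X$ on $U_j$ and
\[
X_j(x,s)=X^\top(x,\tau(s))+\xi(x,\tau(s))\,\partial_s\qquad\text{for }s\geq0.
\]
Since $0\leq\tau',\ell'\leq1$, we have $|\nabla X_j|\leq C$ with $C$ independent of $j$. Let $H_t$ be the divergence of $\partial_s$ on $\{s=t\}$ in the metric $g$. The divergence of $X_j$ along the slice through $(x,s)$ is
\[
\Div_{g_{\tau(s)}}X^\top+\xi\,\big(\tau'(s)H_{\tau(s)}-n\beta_j\ell'(s)\big),
\]
whereas $\Div_{\Sigma_j}X=\Div_{g_0}X^\top+\xi H_0$. We have $0\leq\tau\leq\beta_j\to0$, and $H_0\to0$ uniformly near $\spt X$ because $\Sigma$ is minimal. Hence, uniformly on the end,
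\[
\big|\Div_PX_j(x,s)-\Div_{\Sigma_j}X(x)\big|\leq o(1)+C|\nabla^Ps|.
\]
By \eqref{Eq:tilt}, $\delta V_j(X)=\delta S_j(X_j)+o(1)=o(1)$. This proves the claim.

\medskip
\noindent{\bf Step 4.} By Proposition \ref{Prop:mp}, there is $t\in(0,\delta)$ such that $\spt\|V\|$ misses $U\cap K^{2t}$. By the monotonicity formula, $\spt\|S_j\|$ misses $\{\dist(\cdot,K)=t\}$ for large $j$. By Step 1, it then lies in $U\setminus K^t$, where $h_j=g$. Proposition \ref{Prop:core}(ii) shows that $S_j=m_j|\Gamma_j|$ with $\Gamma_j\in\cM$ contained in $U$. Along a subsequence, $\Gamma_j=\Gamma$ and $m_j=m$ are constant. By Step 2, $\widehat\omega_p=m\Area(\Gamma)$.

Suppose $a(\Gamma)=2\Area(\Gamma)$. Fix points $x_+,x_-$ just on either side of a point of $\reg\Gamma$. By Proposition \ref{Prop:core}(iii), a path in $U\setminus\Gamma$ joins $x_+$ to a point of $G\cdot x_-$. For large $j$ this path lies in $U_j$. So the function $u_\infty$ of Theorem \ref{Thm:minmax}(iii) takes the same value at $x_+$ and $x_-$, and $m$ is even.
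\end{proof}

\section{Proof of the Main Theorem}\label{Sec:proof}

\begin{proof}[Proof of Theorem \ref{main.thm}]
The singular set of a member of $\cM$ is $G$-invariant and has dimension at most $n-7$. So it contains no orbit of dimension at least $n-6$, that is, of codimension at most $7$. It remains to show that $\cM$ is infinite. Suppose not, and let $U$ be given by Proposition \ref{Prop:core}.

\medskip
\noindent{\bf Case 1: $U\neq M$.} We use the arithmetic argument of Song \cite{Song}. By \eqref{Eq:growth}, the sequence $\widehat\omega_p-pA$ is nondecreasing and bounded. Hence
\begin{equation}\label{Eq:gap}
\widehat\omega_p\to\infty,\qquad\widehat\omega_{p+1}-\widehat\omega_p\to A.
\end{equation}
By Proposition \ref{Prop:confine}, $U$ contains members of $\cM$, and each $\widehat\omega_p$ is a multiple of one of finitely many numbers $a_1\leq\dots\leq a_m$ with $a_1>A$.

Fix $\eps>0$ with $a_1-2\eps>A$. By recurrence in the torus $\prod_i\R/a_i\mathbb Z$, there are arbitrarily large $t$ that lie within $\eps$ of a multiple of every $a_i$. For such $t$, the interval $(t+\eps,\,t+a_1-\eps)$ contains no $\widehat\omega_p$. So $\widehat\omega_{p+1}-\widehat\omega_p\geq a_1-2\eps$ for infinitely many $p$, contradicting \eqref{Eq:gap}.

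\medskip
\noindent{\bf Case 2: $U=M$.} Here we use the counting argument of Marques--Neves \cite{MN}, together with a perturbation of the metric as in \cite{IMN}. Let $\cA$ consist of $0$ and the positive integer multiples of the areas of the members of $\cM$. There is $C\geq1$ such that $\cA\cap[0,t]$ has at most $Ct+1$ elements for every $t$. Any two members of $\cM$ intersect, so every locally stable $G$-varifold in $M$ has mass in $\cA$. By \eqref{Eq:sublinear} and Theorem \ref{Thm:minmax}, $\omega_p^G(M)\in\cA$ for all $p$.

We claim that $\omega_{p+1}^G(M)>\omega_p^G(M)$. The union of the members of $\cM$ is closed and nowhere dense. Choose a smooth $G$-function $0\leq\varphi\leq1$ whose support avoids this union and which equals $1$ on a small closed tube $N_2$. Put $g_t=e^{2t\varphi}g$ for $t>0$. Then
\[
E^g_\eps(u;M)+\big(e^{(n-1)t}-1\big)E^g_\eps(u;N_2)\leq E^{g_t}_\eps(u;M)\leq e^{(n+1)t}E_\eps^g(u;M).
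\]
Hence $\omega^G_{p+1}(M,g_t)\to\omega^G_{p+1}(M,g)$ as $t\to0$. By Lemma \ref{Lem:lower} with $N_1=M$, also $\omega^G_{p+1}(M,g_t)>\omega^G_p(M,g)$.

Let $V_t$ be the varifold of Theorem \ref{Thm:minmax} realizing $\omega_{p+1}^G(M,g_t)$. By Theorem \ref{Thm:known}(iii), any limit of $V_t$ as $t\to0$ has property $(I_{p+1})$. By Lemma \ref{Lem:index}, such a limit is supported on members of $\cM$. The monotonicity formula then shows that $\spt\|V_t\|$ avoids $\spt\varphi$ for small $t$. So $V_t$ is locally stable for $g$, and $\omega_{p+1}^G(M,g_t)\in\cA$. Since $\cA$ is discrete, $\omega_{p+1}^G(M,g_t)=\omega^G_{p+1}(M,g)$ for small $t$. This proves the claim.

The claim gives $p\leq C\omega_p^G(M)+1$ for all $p$. This contradicts \eqref{Eq:sublinear} with $a=1/(2C)$.
\end{proof}

Corollary \ref{Cor:Yau} is the case $G=\{e\}$, for which $\Cohom(G)=n+1\geq3$.

\appendix

\section{A Maximum Principle at a Singular Boundary}\label{App:mp}

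We prove Proposition \ref{Prop:mp}. Step 2 is a variant of the maximum principles of Solomon--White \cite{SW} and White \cite{Wh2}; we include it because $V$ is not assumed to be integral on $\Sigma$. Step 3 is a removable singularity argument in the spirit of Harvey--Lawson \cite{HL1}. Near $\reg\Sigma$ we use Fermi coordinates $(x,t)$ with $t>0$ in $D$.

\medskip
\noindent{\bf Step 1.} \emph{$V$ is stationary away from $\sing\Sigma$, and $P=T_x\Sigma$ for $V$-almost every $(x,P)$ over $\reg\Sigma$.}

By hypothesis, $\delta V$ vanishes on fields that are tangent to $\Sigma$ and vanish near $\sing\Sigma$. Let $\zeta\geq0$ be supported near a smooth point. Let $\vartheta_r=\vartheta(t/r)$, where $\vartheta$ decreases from $1$ near $0$ to $0$ on $[1,\infty)$. Letting $r\to0$ in $\delta V(\zeta t\vartheta_r\nabla t)=0$ gives $\int_\Sigma\zeta|\nabla^Pt|^2\,dV=0$, which is the second assertion. Since $\vartheta'\leq0$,
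\[
0\leq\delta V(\zeta\nabla t)=\delta V(\zeta\vartheta_r\nabla t)\leq\int\vartheta_r\Div_P(\zeta\nabla t)\,dV\longrightarrow\int_\Sigma\zeta\Delta t\,d\|V\|=0,
\]
because $\Sigma$ is minimal. The first assertion follows by linearity.

\medskip
\noindent{\bf Step 2.} \emph{The closure of $T=\spt\|V\|\cap D$ does not meet $\reg\Sigma$.}

Let $B$ be a small connected open subset of $\reg\Sigma$. By Step 1 and the monotonicity formula, the density $\theta$ of $V$ exists near $B$, is finite and upper semicontinuous, and $V\llcorner B=\theta|B|$. Let $\theta_0=\inf_B\theta$. Then $V-\theta_0|B|$ is a stationary varifold near $B$, with density at least $1$ on $T$. By upper semicontinuity, $\theta\geq\theta_0+1$ on $\overline T\cap B$. Thus
\[
B'=\{x\in B:\theta(x)<\theta_0+1\}
\]
is open, nonempty and disjoint from $\overline T$. By the constancy theorem, $\theta$ is locally constant on $B'$. We show that $B'=B$.

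If not, there is a small geodesic ball $B''\subset B'$ of $\Sigma$, compactly contained in $B$, whose boundary contains a point $x_0\notin B'$. On $B''$, $\theta$ equals a constant $c<\theta_0+1$. Let $R$ be the radius of $B''$, let $\varrho$ be the distance in $\Sigma$ to its center, and put
\[
w=e^{-\alpha\varrho^2}-e^{-\alpha R^2},\qquad\phi(x,t)=\gamma w(x)-t.
\]
On the region $\{R/2\leq\varrho\leq R,\ 0\leq t\leq\gamma w\}$, the plane $\nabla\phi^\perp$ makes an angle $O(\gamma)$ with $\nabla t^\perp$. Also $|\Delta t|\leq C_1t$ and $D^2t(\nabla t,\cdot)=0$, where $C_1$ does not depend on $\alpha$ or $\gamma$. Therefore
\[
\tr_{\nabla\phi^\perp}D^2\phi\geq\gamma(\Delta_\Sigma w-C_1w)-O(\gamma^2)>0
\]
there, if $\alpha$ is large and then $\gamma$ is small.

Since $\overline T$ misses $B''$, for small $\gamma$ we have $\phi<0$ at the points of $\overline T$ over $\{\varrho\leq R/2\}$. Also $\phi\leq0$ over $\partial B''$. A positive maximum of $\phi$ on the part of $\overline T$ over $\overline{B''}$ would thus be a local maximum on $T$ in the above region, contradicting \eqref{Eq:mp}. Hence $V=c|\Sigma|$ in the open set $\{x\in B'',\ |t|<\gamma w(x)\}$.

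Let $\mathbf C$ be a tangent varifold of $V$ at $x_0$. It is stationary and supported in a half-space $\{y_{n+1}\geq0\}$, and $y\in P$ for $\mathbf C$-almost every $(y,P)$ by the monotonicity formula. Testing with $\vartheta(|y|/r)\,\partial_{n+1}$ shows that $\mathbf C$ is supported in $\{y_{n+1}=0\}$. By the constancy theorem, it is this hyperplane with multiplicity $\theta(x_0)$. But $\nabla w(x_0)\neq0$, so by the previous paragraph $\mathbf C$ has multiplicity $c$ on an open half of the hyperplane. Hence $\theta(x_0)=c$, contradicting $x_0\notin B'$.

\medskip
\noindent{\bf Step 3.} By Step 2, $V'=V\llcorner D$ is stationary away from $\sing\Sigma$. If $\sing\Sigma=\emptyset$ we are done, so assume $n\geq7$. We claim that \emph{$V'$ is stationary everywhere}.

Let $a=n-3$ and $r=\dist(\cdot,y)$. For small $r$,
\[
\tr_PD^2r^{-a}=ar^{-a-2}\big((n-1)|\nabla^Pr|^2-n+O(r^2)\big)\leq0.
\]
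Multiplying by a fixed cutoff gives functions $0\leq\varphi_y\leq r^{-a}$, equal to $r^{-a}$ near $y$, with $\tr_PD^2\varphi_y\leq C$ away from $y$. Given a small $\eps>0$, cover $\sing\Sigma$ by finitely many balls $B_{r_i}(y_i)$ with $y_i\in\sing\Sigma$ and $\sum r_i^a<\eps$. Put $\psi=\sum r_i^a\varphi_{y_i}$. Then $\psi>1$ on these balls, $\tr_PD^2\psi\leq C\eps$, and $\psi\leq\eps\dist(\cdot,\sing\Sigma)^{-a}$.

The function $\zeta=(1-\psi)_+^2$ is $C^1$ and vanishes near $\sing\Sigma$. From $\delta V'(\zeta\nabla\psi)=0$ we get
\[
\int|\nabla^P\zeta|^2\,dV'\leq4\int(1-\psi)_+|\nabla^P\psi|^2\,dV'=2\int\zeta\,\tr_PD^2\psi\,dV'\leq C\eps.
\]
As $\eps\to0$, $\zeta\to1$ outside $\sing\Sigma$. For any $X$, passing to the limit in $\delta V'(\zeta X)=0$ gives $\delta V'(X)=0$, which proves the claim.

Now $V'$ and $|\Sigma|$ are stationary integral varifolds whose supports meet only in $\sing\Sigma$. By Theorem \ref{Thm:known}(ii), the supports are disjoint. \qed

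\section{An Obstacle Lemma for $\lambda$-Sets}\label{App:dist}

\begin{lemma}\label{Lem:dist}
There are $r_0,C_0>0$, depending only on the closed ambient manifold, with the following property. Let $Z$ be a nonempty $\lambda$-set, $d=\dist(\cdot,Z)$, $0<r<r_0$ and $\mu>\lambda+C_0r$. Suppose $\Omega$ minimizes $\Per-\mu\Vol$ among the sets between $\{d\leq r/2\}$ and a given set containing $\{d\leq r\}$. Then $\Omega$ contains $\{d<r\}$ up to a null set.
\end{lemma}

\begin{proof}
We first show, as in \cite{Wh3}, that
\begin{equation}\label{Eq:lap}
\Delta d\leq\lambda+C_0d\qquad\text{on }\{0<d<r_0\},
\end{equation}
where $r_0$ is less than the injectivity radius. Let a smooth $\phi$ touch $d$ from below at $y$, and let $\gamma$ be a unit speed shortest geodesic from a point $x\in Z$ to $y$. Then $\phi$ also touches $\dist(\cdot,x)$ from below at $y$. So $\nabla\phi(y)=\gamma'$ and $D^2\phi(\gamma',\gamma')\leq0$.

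For a small vector $v$ at $x$, let $v_t$ be its parallel translate along $\gamma$, and let $l(v)$ be the length of the curve $t\mapsto\exp_{\gamma(t)}v_t$. By the variation formulas, $dl(0)=0$ and $|D^2l(0)|\leq Cd(y)$. Define
\[
f(\exp_xv)=\phi(\exp_yv_{d(y)})-l(v).
\]
Then $f\leq0=f(x)$ on $Z$ near $x$, and $\nabla f(x)=\gamma'(0)$. So \eqref{Eq:mp} gives $\tr_{\gamma'^\perp}D^2\phi\leq\lambda+C_0d(y)$. This proves \eqref{Eq:lap} in the viscosity sense. Since $d$ is locally semiconcave there, it also holds in the sense of distributions.

Put $\lambda'=\lambda+C_0r$. Smoothing $d$ by the heat semigroup gives functions $d_k\to d$ in $H^1$ with $|\nabla d_k|\leq1+o(1)$ everywhere and $\Delta d_k\leq\lambda'+o(1)$ on $\{r/2\leq d\leq r\}$. Let $v=\min\{1,2(1-d/r)_+\}$. Apply the divergence theorem to $v\nabla d_k$ on the complement $\Omega^c$ and let $k\to\infty$. We get
\[
\int_{\Omega^c}|\nabla v|\leq\lambda'\int_{\Omega^c}v+\int_{\partial^*\Omega}v .
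\]
The function $w=\max\{1_\Omega,v\}$ has total variation $\int_{\Omega^c}|\nabla v|+\int_{\partial^*\Omega}(1-v)$, and its superlevel sets are competitors for $\Omega$. By the co-area formula,
\[
0\leq\int|Dw|-\mu\int w-\big(\Per(\Omega)-\mu\Vol(\Omega)\big)\leq(\lambda'-\mu)\int_{\Omega^c}v.
\]
Since $\mu>\lambda'$, we conclude that $v=0$ almost everywhere on $\Omega^c$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{All} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972), 417--491.

\bibitem{Alm} F. J. Almgren, \emph{The theory of varifolds}, mimeographed notes, Princeton, 1965.

\bibitem{BCW} C. Bellettini, O. Chodosh and N. Wickramasekera, \emph{Curvature estimates and sheeting theorems for weakly stable CMC hypersurfaces}, Adv. Math. 352 (2019), 133--157.

\bibitem{BW} C. Bellettini and N. Wickramasekera, \emph{Stable prescribed-mean-curvature integral varifolds of codimension 1: regularity and compactness}, arXiv:1902.09669.

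\bibitem{CGM} R. Caju, P. Gaspar and J. Marx-Kuo, \emph{Equivariant Allen--Cahn solutions and the existence of cohomogeneity 2 minimal surfaces}, arXiv:2607.21789.

\bibitem{Dey} A. Dey, \emph{Existence of multiple closed CMC hypersurfaces with small mean curvature}, J. Differential Geom. 125 (2023); arXiv:1910.00989.

\bibitem{FR} E. Fadell and P. Rabinowitz, \emph{Generalized cohomological index theories for Lie group actions with an application to bifurcation questions for Hamiltonian systems}, Invent. Math. 45 (1978), 139--174.

\bibitem{GG} P. Gaspar and M. A. M. Guaraco, \emph{The Allen--Cahn equation on closed manifolds}, Calc. Var. Partial Differential Equations 57 (2018); arXiv:1608.06575.

\bibitem{Gho} N. Ghoussoub, \emph{Location, multiplicity and Morse indices of min-max critical points}, J. Reine Angew. Math. 417 (1991), 27--76.

\bibitem{Gro} M. Gromov, \emph{Plateau--Stein manifolds}, Cent. Eur. J. Math. 12 (2014), 923--951.

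\bibitem{Gua} M. A. M. Guaraco, \emph{Min-max for phase transitions and the existence of embedded minimal hypersurfaces}, J. Differential Geom. 108 (2018), 91--133.

\bibitem{HL1} F. R. Harvey and H. B. Lawson, \emph{Extending minimal varieties}, Invent. Math. 28 (1975), 209--226.

\bibitem{HL2} F. R. Harvey and H. B. Lawson, \emph{$p$-convexity, $p$-plurisubharmonicity and the Levi problem}, Indiana Univ. Math. J. 62 (2013), 149--169.

\bibitem{HST} T. Harz, N. Shcherbina and G. Tomassini, \emph{On defining functions for unbounded pseudoconvex domains}, arXiv:1405.2250.

\bibitem{HT} J. E. Hutchinson and Y. Tonegawa, \emph{Convergence of phase interfaces in the van der Waals--Cahn--Hilliard theory}, Calc. Var. Partial Differential Equations 10 (2000), 49--84.

\bibitem{Ilm} T. Ilmanen, \emph{A strong maximum principle for singular minimal hypersurfaces}, Calc. Var. Partial Differential Equations 4 (1996), 443--467.

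\bibitem{IMN} K. Irie, F. C. Marques and A. Neves, \emph{Density of minimal hypersurfaces for generic metrics}, Ann. of Math. 187 (2018), 963--972.

\bibitem{Ket} D. Ketover, \emph{Equivariant min-max theory}, arXiv:1612.08692.

\bibitem{LW} X. Li and T. Wang, \emph{Infinite existence of equivariant minimal hypersurfaces}, arXiv:2604.13422.

\bibitem{Li} Y. Li, \emph{Existence of infinitely many minimal hypersurfaces in higher-dimensional closed manifolds with generic metrics}, J. Differential Geom. 124 (2023), 381--395.

\bibitem{Liu} Z. Liu, \emph{The existence of embedded $G$-invariant minimal hypersurface}, Calc. Var. Partial Differential Equations 60 (2021); arXiv:1812.02315.

\bibitem{MN} F. C. Marques and A. Neves, \emph{Existence of infinitely many minimal hypersurfaces in positive Ricci curvature}, Invent. Math. 209 (2017), 577--616.

\bibitem{Mod} L. Modica, \emph{The gradient theory of phase transitions and the minimal interface criterion}, Arch. Rational Mech. Anal. 98 (1987), 123--142.

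\bibitem{Pit} J. T. Pitts, \emph{Existence and regularity of minimal surfaces on Riemannian manifolds}, Princeton University Press, 1981.

\bibitem{SS} R. Schoen and L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. 34 (1981), 741--797.

\bibitem{Sim} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.

\bibitem{SW} B. Solomon and B. White, \emph{A strong maximum principle for varifolds that are stationary with respect to even parametric elliptic functionals}, Indiana Univ. Math. J. 38 (1989), 683--691.

\bibitem{Song} A. Song, \emph{Existence of infinitely many minimal hypersurfaces in closed manifolds}, Ann. of Math. 197 (2023), 859--895.

\bibitem{TW} Y. Tonegawa and N. Wickramasekera, \emph{Stable phase interfaces in the van der Waals--Cahn--Hilliard theory}, J. Reine Angew. Math. 668 (2012), 191--210.

\bibitem{W1} T. Wang, \emph{Min-max theory for $G$-invariant minimal hypersurfaces}, J. Geom. Anal. 32 (2022); arXiv:2009.10995.

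\bibitem{W2} T. Wang, \emph{Min-max theory for free boundary $G$-invariant minimal hypersurfaces}, Adv. Math. 425 (2023); arXiv:2208.07187.

\bibitem{W3} T. Wang, \emph{Generic density of equivariant min-max hypersurfaces}, arXiv:2309.09527.

\bibitem{Wh1} B. White, \emph{Which ambient spaces admit isoperimetric inequalities for submanifolds?}, J. Differential Geom. 83 (2009), 213--228.

\bibitem{Wh2} B. White, \emph{The maximum principle for minimal varieties of arbitrary codimension}, Comm. Anal. Geom. 18 (2010), 421--432.

\bibitem{Wh3} B. White, \emph{Controlling area blow-up in minimal or bounded mean curvature varieties}, J. Differential Geom. 102 (2016), 501--535.

\bibitem{Wic} N. Wickramasekera, \emph{A general regularity theory for stable codimension 1 integral varifolds}, Ann. of Math. 179 (2014), 843--1007.

\bibitem{Yau} S.-T. Yau, \emph{Problem section}, in Seminar on Differential Geometry, Princeton University Press, 1982, 669--706.

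\end{thebibliography}

\end{document}
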